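\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SR}{\operatorname{SR}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
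\newcommand{\cI}{\mathcal{I}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The Funk Transform and the Systolic Ratio]{On the Funk Transform and the Systolic Ratio of Compact Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the symmetric metric of an irreducible simply connected compact symmetric space is a strict local maximum of the systolic ratio, among all Riemannian metrics up to homothety, if and only if the space is neither a sphere nor Hermitian of rank at least two. In higher rank these local maxima are not Zoll metrics. The proof rests on a study of the integrals of symmetric $2$-tensors over the shortest closed geodesics.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g_0)$ be a compact symmetric space of dimension $n$ which is irreducible and simply connected. We scale $g_0$ so that its shortest closed geodesics have length $2\pi$, and write $\Xi$ for the manifold of these geodesics, parametrized by arc length. The {\it Funk transform} of a symmetric $2$-tensor $h$ on $M$ is the function
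$$
\hat h(\gamma)=\frac1{2\pi}\int_0^{2\pi}h(\dot\gamma,\dot\gamma)\,dt,\qquad \gamma\in\Xi .
$$
It measures to first order how the lengths of these geodesics change when $g_0$ is deformed in the direction $h$. The corresponding nonlinear quantity is the length $\ell(g)$ of a shortest closed geodesic of a metric $g$, or its scale invariant form, the {\it systolic ratio}
$$
\SR(g)=\ell(g)^n/\Vol(M,g).
$$

We have two main results.

\begin{theorem}\label{main}
{\rm (1)} Suppose that $M$ is neither a sphere nor Hermitian of rank at least two. Then there are $k\in\mathbb N$ and $\varepsilon>0$ such that every smooth Riemannian metric $g$ with $\|g-g_0\|_{C^k}<\varepsilon$ satisfies
$$
\SR(g)\le \SR(g_0),
$$
with equality only if $g$ is isometric to a constant multiple of $g_0$.

{\rm (2)} On the remaining spaces, every $C^\infty$-neighborhood of $g_0$ contains metrics $g$ with $\SR(g)=\SR(g_0)$ which are not isometric to a multiple of $g_0$.
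\end{theorem}

\begin{theorem}\label{stability}
Let $M$ be as in Theorem \ref{main} {\rm (1)}. The space $\cN$ of divergence free symmetric $2$-tensors $h$ with $\hat h=0$ is finite dimensional. There is a constant $C$ such that
$$
\|h\|_{H^2(M)}\le C\,\|\hat h\|_{H^3(\Xi)}
$$
for all smooth divergence free $h$ that are $L^2$-orthogonal to $\cN$.
\end{theorem}

For example, a metric on a simply connected compact simple Lie group which is close to the bi-invariant one and has the same volume is either isometric to it or has a shorter closed geodesic. The injectivity radius satisfies $i(g)\le\ell(g)/2$, with equality for $g_0$. Hence Theorem \ref{main} (1) also holds for the isoembolic ratio $i(g)^n/\Vol(M,g)$.

We call a tensor {\it trivial} if it is a Lie derivative of the metric. Trivial tensors integrate to zero over all closed geodesics. We shall use the following converse.

\begin{theorem}[Michel \cite{Mi}, Tsukamoto \cite{Ts}]\label{MT}
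On a real, complex, quaternionic or octonionic projective space other than a projective line, a symmetric $2$-tensor whose integrals over all closed geodesics vanish is trivial.
\end{theorem}

Funk \cite{Fu} introduced his transform in order to deform the round two-sphere without changing the lengths of its closed geodesics; see also \cite{Gu}. Helgason \cite{He2} studied it for functions on compact symmetric spaces, and Klein, Thorbergsson and Verh\'oczki \cite{KTV} proved that it is injective on functions unless $M$ is a sphere. This is the case of conformal deformations. For tensors the space $\cN$ can be nonzero, see Remark \ref{example}, so that Theorem \ref{main} cannot be decided at first order. The transform of tensors over {\it all} closed geodesics of a Grassmannian is treated by Gasqui and Goldschmidt \cite{GG}.

The variational study of $\SR$ at symmetric metrics goes back to Berger \cite{Be}. Local maximality is known for Zoll metrics, whose geodesics are all closed and of the same length. \'Alvarez Paiva and Balacheff \cite{APB} proved a version for one-parameter deformations. The round two-sphere was settled in \cite{ABHS}, and the general case by Abbondandolo and Benedetti \cite{AB}. Together with Kiyohara's local rigidity theorem \cite{Ki}, this gives Theorem \ref{main} (1) in rank one.

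The method of \cite{AB} applies to Finsler metrics as well, and for this reason it cannot extend to higher rank: among Finsler metrics, only Zoll metrics are critical for $\SR$ \cite{APB}. As far as we know, Theorem \ref{main} gives the first smooth local maxima of $\SR$ on simply connected manifolds that are not Zoll. We leave open whether the Hermitian spaces of higher rank are local maxima in the non-strict sense; see Section \ref{sec:conj}.

\section{Helgason Spheres and Flats}\label{sec:prelim}

Write $M=G/K$ with $G$ compact and simply connected. Let $\fg=\fk+\fp$ be the Cartan decomposition, with involution $\theta$, and let $\fa\subset\fp$ be a maximal abelian subspace, of dimension $r$. We regard the restricted roots as vectors in $\fa$, so that a unit vector $H\in\fa$ and a vector of the root space $\fp_\alpha$ span a plane of curvature $\la\alpha,H\ra^2$. Let $\Phi$ be the set of longest roots.

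By \cite{He1}, Chapter VII, \S11, the elements of $\Phi$ are unit vectors, and the initial vectors of the geodesics in $\Xi$ issuing from the base point form the single orbit $O=K\Phi$. For $\alpha\in\Phi$, the space $\R\alpha+\fp_\alpha$ is tangent to a totally geodesic sphere of curvature one, a {\it Helgason sphere}. The $2$-planes in $\fp$ tangent to Helgason spheres will be called {\it Helgason planes}. They form one $K$-orbit. All invariant measures below have mass one. A quadratic form and its polarization are denoted by the same letter.

By the classification of symmetric spaces, those in Theorem \ref{main} (1) fall into three classes:
\begin{itemize}
\item[I.] the projective spaces over $\C$, $\HH$ and the octonions, other than lines;
\item[II.] the groups $\Sp(r)$ and the quaternionic Grassmannians, with $r\ge2$;
\item[III.] the spaces with $r\ge 2$ whose root system is not of type $C_r$ or $BC_r$.
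\end{itemize}
Here $B_2$ counts as $C_2$. In class III, $\Phi$ is an irreducible simply laced root system spanning $\fa$.

A {\it root plane} is a plane in $\fa$ spanned by two elements of $\Phi$. It is {\it square} or {\it hexagonal} according as it contains four or six of them. We write a subsystem of type $A_3$ as $\{(\pm e_i\pm e_j)/\sqrt2\}$ with $e_1,e_2,e_3$ orthonormal. Its square planes are the three coordinate planes, and its four hexagonal planes have the normals $(1,\pm1,\pm1)$.

\begin{lemma}\label{rootplanes}
Let $M$ be of class {\rm III}, let $q$ be a quadratic form on $\fa$, and let $\mu\in\fa$.

{\rm (1)} If $q$ vanishes on $\Pi\cap\mu^\perp$ for all root planes $\Pi$, then it vanishes on $\mu^\perp$.

{\rm (2)} Every square plane belongs to a subsystem of $\Phi$ of type $A_3$.

{\rm (3)} If $\Phi$ is of type $A_3$ and $\mu$ is not a nonzero multiple of some $e_i$, then the hexagonal planes suffice in {\rm (1)}.
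\end{lemma}

\begin{proof}
The sum of the simple roots along a path in the Dynkin diagram of $\Phi$ is a root. Induction on the length of the path shows that a quadratic form vanishing on $\Phi$ is zero. This proves (1) and (3) for $\mu=0$. Otherwise choose $v\in\Phi$ with $\la\mu,v\ra\ne0$, and let $\pi$ be the projection onto $\mu^\perp$ along $v$. Then $q\circ\pi$ vanishes on $\Phi$, and (1) follows.

If $v,z\in\Phi$ are orthogonal, then $\la v,\cdot\ra\la z,\cdot\ra$ is nonzero at some element of $\Phi$. Together with $v$ and $z$, it generates a subsystem of type $A_3$. This proves (2).

In (3), the four normals form a quadrangle in the projective plane, with diagonal points $e_1,e_2,e_3$. Any other point is joined to the vertices by at least three different lines. So $q$ vanishes on three different lines of the plane $\mu^\perp$.
\end{proof}

For $\Sp(r)$ the cone over $O$ consists of the matrices $aia^*$ with $a\in\HH^r$. For a quaternionic Grassmannian we have $\fp=\HH^{r\times s}$, and the cone consists of the matrices $ab^*$ with $a\in\HH^r$, $b\in\HH^s$.

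\begin{lemma}\label{noquadric}
For these spaces, including those with $r=1$, no nonzero quadratic form on $\fp$ vanishes on $O$.
\end{lemma}

\begin{proof}
The space $\fp_\C$ consists of the symmetric $2r\times2r$ matrices, respectively of all $2r\times 2s$ matrices. The Zariski closure of the cone is the set of matrices of rank at most two. It contains all sums of two matrices of rank one, so the claim follows by polarization.
\end{proof}

For a symmetric $2$-tensor $h$ we set
\begin{align*}
\rho_h(v\wedge w)={}&\nabla^2_{v,v}h(w,w)+\nabla^2_{w,w}h(v,v)-(\nabla^2_{v,w}+\nabla^2_{w,v})h(v,w)\\
&+h(R(v,w)w,v)-h(R(v,w)v,w).
\end{align*}
This is the restriction of a quadratic form on $\Lambda^2TM$ to the decomposable bivectors. On a totally geodesic surface, $-\rho_h/2$ is the variation of the Gaussian curvature in the direction $h$. It therefore vanishes if $h$ is trivial on that surface. Up to sign, the principal symbol of $h\mapsto\rho_h$ at a covector $\xi$ sends $q$ to
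\begin{equation}\label{symbol}
v\wedge w\mapsto q\big(\xi(v)w-\xi(w)v\big).
\end{equation}

\begin{lemma}\label{hex}
Let $\Pi$ be a hexagonal plane. There is a plane $\sigma_\Pi\subset\fp$, tangent to a totally geodesic immersed $\R P^2$ whose geodesics belong to $\Xi$, with the following property. A quadratic form $\rho$ on $\Lambda^2\fp$ that vanishes on the Helgason planes and on the $K$-conjugates of $\sigma_\Pi$ vanishes on $\Pi$.
\end{lemma}

\begin{proof}
In the noncompact dual of $\fg$, choose root vectors for two simple roots of $\Phi\cap\Pi$. By the Serre relations, these and their images under $\theta$ generate $\mathfrak{sl}(3,\R)$. So $\Pi$ is a maximal abelian subspace of a Lie triple system $\fp'$ of type $\SU(3)/\SO(3)$. We identify $\fp'$ with the traceless symmetric $3\times3$ matrices.

For $y\in S^2$, let $\sigma_j(y)$, $j=1,2$, be the unit bivector of the plane in $\fp'$ on which the rotations about $y$ act with speed $j$. Then $\sigma_2(y)$ is a Helgason plane. The plane $\sigma_1(y)$ is a Lie triple system of curvature $1/4$ whose unit vectors lie in $O$. We take it as $\sigma_\Pi$.

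We have $\Lambda^2\fp'=V_1\oplus V_3$, where $V_l$ is the representation of $\SO(3)$ on the spherical harmonics of degree $l$. Moreover $A=\sigma_1+2\sigma_2$ lies in $V_1$ and $B=2\sigma_1-\sigma_2$ lies in $V_3$. The hypothesis says that $\rho(A+2B)=\rho(2A-B)=0$ for all $y$. Adding these equations gives $\rho(B)=-\rho(A)$, so the function $\rho(B)$ on $S^2$ has components of degrees $0$ and $2$ only. Since $\rho(A,B)$ has mean zero, the first equation shows that $\rho(B)$ has mean zero.

The products of two harmonics of degree three span $V_0+V_2+V_4+V_6$, which has dimension $28=\dim S^2V_3$. Hence $\rho|V_3\mapsto\rho(B)$ is injective, and $\rho|V_3$ is of type $V_2$. The bivector of $\Pi$ lies in $V_3$ because $\Pi$ is abelian, and the octahedral group fixes it up to sign. That group has no invariants in $V_2$. Thus $\rho(\Pi)=0$.
\end{proof}

For $x\in G$ we expand the pull-back of $h$ under $\fa\ni H\mapsto x\exp(H)K$ in a Fourier series $\sum_\mu q_\mu(x)e^{i\la\mu,H\ra}$. Its coefficients are complex quadratic forms on $\fa$. We say that $h$ is {\it trivial along} a subspace $\Pi\subset\fa$ if $q_\mu(x)$ vanishes on $\Pi\cap\mu^\perp$ for all $x$ and $\mu$. Thus $\hat h=0$ if and only if $h$ is trivial along the lines $\R v$, $v\in\Phi$.

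\section{Proof of Theorem \ref{stability}}

As in \cite{KTV}, we use the antipodal maps of the Helgason spheres. Restriction to real projective subspaces is a familiar device for tensors; compare \cite{GG,EG}. For a plane $\sigma\subset\fp$, let $\rho^\sigma$ be the function $x\mapsto\rho_h(x\sigma)$ on $G$.

On the unit two-sphere, $h$ is the sum of a trivial tensor and $2\varphi$ times the metric. Then $\rho_h=2(\Delta+2)\varphi$, and $\hat h$ is twice the average of $\varphi$ over great circles. This averaging multiplies the harmonics of even degree $l$ by the Legendre value $P_l(0)$, and $|P_l(0)|\ge c(1+l)^{-1/2}$. So the $L^2$-norm of the even part of $\rho_h$ is at most $C\|\hat h\|_{H^3}$. We apply this to all translates of our surfaces and integrate over $G$. We obtain
\begin{equation}\label{surfaces}
\|\rho^{\sigma_\Pi}\|\le C\|\hat h\|_{H^3},\qquad \|\rho^\sigma+\tau\rho^\sigma\|\le C\|\hat h\|_{H^3}.
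\end{equation}
Here $\sigma$ is a Helgason plane containing $v\in\Phi$, and $\tau$ is right translation by $a=\exp(\pi v)$.

Let $E$ be the orthogonal projection of $L^2(G)$ onto the sum of those right $K$-types that occur in $S^2\Lambda^2\fp$. Then $E\rho^\sigma=\rho^\sigma$. We claim that $E\tau E$ is compact.

Since $M$ is not a sphere, there is a root $\beta$ with $\la\beta,v\ra=1/2$, and $\mathrm{Ad}(a)$ maps the root space $\fk_\beta$ to $\fp_\beta$. As $\fk$ is a maximal subalgebra, $K$ and $K'=aKa^{-1}$ generate $G$. For large $m$, the product map $(K\times K')^m\to G$ is thus a submersion at some point, and by analyticity almost everywhere; compare \cite{Ra}. Consequently $(E\tau E\tau^{-1})^m$ is convolution with an integrable function, and is compact. The self-adjoint operator $(E\tau E)(E\tau E)^*$ therefore has a compact power, which proves the claim. Now \eqref{surfaces} gives
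\begin{equation}\label{helg}
\|\rho^\sigma\|\le C\|\hat h\|_{H^3}+\|E\tau E\rho^\sigma\|.
\end{equation}

Next let $\xi\ne0$ be real. Suppose that the form \eqref{symbol} vanishes on the Helgason planes and, in class III, on the conjugates of the planes $\sigma_\Pi$. We show that $q$ vanishes on $\xi^\perp$.

In class I, a generic vector of $\xi^\perp$ lies in a Helgason plane that is not contained in $\xi^\perp$, and the claim follows.

In class II, let $\pi$ be the map $a\mapsto aia^*$, respectively $(a,b)\mapsto ab^*$. The quadratic form $\xi\circ\pi$ is indefinite of rank at least four. It defines an irreducible quadric with Zariski dense real points. The covector $\xi$ annihilates the Helgason sphere in the direction of the image point only on the proper subvariety $a^*\xi a=0$, respectively $a^*\xi b=0$. Hence $\xi\circ\pi$ divides $q\circ\pi$. In the first case, the quotient is a quadratic form that is invariant under $a\mapsto ae^{it}$ and odd under $a\mapsto aj$. In the second case, it is an $\Sp(1)$-invariant bilinear form. In both cases it equals $\eta\circ\pi$ for a linear form $\eta$, and $q=\xi\eta$ by Lemma \ref{noquadric}.

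In class III, the projection of $K\xi$ to $\fa$ has interior points, by Kostant's convexity theorem. So we may assume that the projection $\mu$ of $\xi$ is generic. By Lemma \ref{hex}, $q$ vanishes on $\Pi\cap\mu^\perp$ for the hexagonal planes $\Pi$. By Lemma \ref{rootplanes}, it then vanishes on $\fa\cap\xi^\perp$. This space contains a regular vector $v$. The argument also applies to the maximal abelian subspace through any $v'\in\xi^\perp$ close to $v$. So $q$ vanishes on an open subset of $\xi^\perp$.

In all cases $q=\xi\eta$. If in addition $q(\xi,\cdot)=0$, then $q=0$. The operators $h\mapsto\rho^\sigma,\rho^{\sigma_\Pi}$ and the divergence therefore form an overdetermined elliptic system. Its standard estimate, together with \eqref{surfaces} and \eqref{helg}, gives
$$
\|h\|_{H^2}\le C\|\hat h\|_{H^3}+\|Th\|
$$
for divergence free $h$, where $T$ is a compact operator on $H^2$. Hence the kernel in $H^2$ is finite dimensional. Being $G$-invariant, it consists of smooth tensors.

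If the asserted estimate failed, there would be divergence free $h_j\perp\cN$ of norm one in $H^2$ with $\hat h_j\to0$ in $H^3$. A subsequence along which $Th_j$ converges would converge to a nonzero element of $\cN$ orthogonal to $\cN$, which is absurd. \qed

\begin{remark}\label{example}
On $\Spin(5)=\Sp(2)$ we have $\cN\neq0$. Identify tangent vectors at $x$ with matrices $v\in\mathfrak{so}(5)$ by left translation. For $a,b\in\R^5$ and $\omega\in\Lambda^2\R^5$, put
$$
h_x(v,v)=\big\la (v^2-\tfrac14\tr v^2)a\wedge x^{-1}b,\ \omega\big\ra .
$$
Averaging along a geodesic replaces $x^{-1}b$ by its projection to $\ker v$. For $v\in O$ this kernel is a line, and $v^2-\frac14\tr v^2$ is the projection onto it. Hence $\hat h=0$. For $v=e_1\wedge e_2$ the average is in general not zero, so $h$ is not trivial.
\end{remark}

\section{Tensors That Are Trivial Along Flats}

For Grassmannians, the next proposition is contained in \cite{GG}. We give a different proof, based on invariant theory, which covers the other spaces too.

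\begin{proposition}\label{flats}
Let $M$ be of class {\rm II} or {\rm III}. A divergence free tensor $h$ which is trivial along $\fa$ vanishes.
\end{proposition}

Let $K_0$ be the centralizer of $\fa$ in $K$, and let $\Gamma$ be the finite group of all $\exp H$ with $H\in\fa$ and $\la\alpha,H\ra\in\pi\Z$ for all roots $\alpha$. It normalizes $K$, and $K\Gamma$ contains the center of $G$. Let $\bar G$ be the adjoint group of $\fg_\C$, and let $L$ be the centralizer of $\fa$ in $\bar G$. We need the following results of Kostant and Rallis \cite{KR}.

\begin{itemize}
\item[(a)] The fixed group $\bar K$ of $\theta$ in $\bar G$ is the image of $K_\C\Gamma$. The ring $\cI=\C[\fp_\C]^K=\C[\fp_\C]^{\bar K}$ is a polynomial ring in $p_1=\frac12\la v,v\ra,p_2,\dots,p_r$, and $\C[\fp_\C]$ is free over it. For a $K$-module $V$, the equivariant polynomial maps $\fp_\C\to V$ form a free $\cI$-module of rank $\dim V^{K_0}$.
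\item[(b)] There is a $\theta$-stable subalgebra $\fs\cong\mathfrak{sl}_2$ whose semisimple generator lies in $\fa_\C$ and has eigenvalue $2$ on all simple restricted root spaces. Its raising element has a nonzero component in each of these spaces.
\item[(c)] Let $e\neq0$ be a nilpotent element of $\fs\cap\fp_\C$. The ideal of polynomials vanishing on $\bar Ke$ is generated by the $p_j$, and the gradients $\nabla p_j(e)$ form a basis of the centralizer $\fp_\C^e$.
\end{itemize}
By (b), the element $e$ is even. For an even nilpotent element, the regular functions on the adjoint orbit are induced from the trivial representation of the centralizer of the semisimple generator \cite{Mc}. So for every $\bar G$-module $V$,
\begin{equation}\label{mcg}
\dim V^{\bar G_e}=\dim V^L .
\end{equation}

\begin{proof}[Proof of Proposition \ref{flats}]
It suffices to show that each isotypic component of $h$ is trivial. Let $V$ be an irreducible $G$-module, with $\fa$-weight spaces $V_\mu$, and let $\cM$ be the $\cI$-module of $K$-equivariant polynomial maps $\varphi:\fp_\C\to V$. The symmetric tensors of type $V^*$ are sums of functions $xv\mapsto\lambda(x\varphi(v))$ on $TM$, where $\lambda\in V^*$. The symmetrized covariant derivative corresponds to the operator $(X\varphi)(v)=v\cdot\varphi(v)$. So we are given $\varphi\in\cM$ of degree two such that each component $\varphi_\mu$ of $\varphi|\fa$ is divisible by $\la\mu,\cdot\ra$; in particular $\varphi_0=0$. We have to show that $\varphi\in X\cM$.

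The group $\Gamma$ acts on $\cM$, commutes with $X$, and acts on each $\varphi_\mu$ by a character. Write $\cM=\cM^+\oplus\cM^-$, where $\cM^+$ consists of the invariants and $\cM^-$ is the sum of the other isotypic components. We may assume that $\varphi$ lies in one of the two summands, which we call $\cM^\pm$. Note that $X$ is injective on $\cM^-$.

\smallskip
{\it Step 1.} Put $(X_j\varphi)(v)=\nabla p_j(v)\cdot\varphi(v)$, so that $X_1=X$. We show that
$$
\mathbf X=(X_1,\dots,X_r):\cM^+\to(\cM^+)^r
$$
has constant rank over $\operatorname{Spec}\cI=\C^r$. We may assume that $\cM^+\ne0$. Then the center acts trivially on $V$, and $\cM^+$ consists of the $\bar K$-equivariant maps. At a generic point the kernel of $\mathbf X$ is $V^L$. By (c), evaluation at $e$ embeds the fiber of $\cM^+$ at the origin into $V^{\bar K_e}$, and it maps the kernel of $\mathbf X$ to vectors annihilated by $\fp^e_\C$.

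Such vectors are fixed by $\bar G_e$. Indeed, this group is generated by its identity component and the centralizer of $\fs$, so we only have to see that the latter lies in $\bar K$. An element $y$ of it lies in $L$. Write $y=ma$ with $m\in\bar K\cap L$ and $a\in\exp\fa_\C$. Then $a^{-2}=y^{-1}\theta(y)$ centralizes $\fs$. By (b), it acts trivially on all simple restricted root spaces. Hence $a^2=1$ and $y\in\bar K$.

By \eqref{mcg}, the rank of $\mathbf X$ does not drop at the origin. By homogeneity it drops nowhere.

The operators $X$ and $\mathbf X$ have the same kernel in $\cM$, namely the maps sending $\fa$ into $V_0$. It follows that $\cM^\pm=\ker X\oplus\cM'$ for a projective module $\cM'$. The operator $\prod_{\mu\neq0}(X-i\la\mu,v\ra)$, where $\mu$ runs over the weights of $V^{K_0}$, has coefficients in $\cI$ and annihilates $\varphi$. Therefore $\varphi=X\psi$ for a unique rational section $\psi$ of $\cM'$, with poles at most along the images of the hyperplanes $\mu^\perp$.

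\smallskip
{\it Step 2.} Let $v_0\in\fa_\C$ be a generic point of one of these hyperplanes. Let $\mathcal O$ be the ring of holomorphic germs at $v_0$ that are invariant under its stabilizer in the Weyl group. If $\varphi\in X(\cM^\pm\otimes\mathcal O)$, then $\psi$ has no pole along the hyperplane.

If $v_0$ is regular, its $K_\C$-orbit is closed, and $\cM\otimes\mathcal O$ consists of all germs $\fa_\C\to V^{K_0}$. Then $\sum_{\mu\neq0}\varphi_\mu/(i\la\mu,v\ra)$ is a local solution.

Now let $v_0\perp\alpha$, where $\alpha$ is an indivisible root. The two products of the factors $t-i\la\mu,v\ra$, over the weights $\mu\in\R\alpha$ and over the other weights, are coprime in $\mathcal O[t]$. They split $\cM^\pm\otimes\mathcal O$ as $\cM_1\oplus\cM_2$. Here $X$ is invertible on $\cM_2$, and the elements of $\cM_1$ have values in $\sum_{\mu\in\R\alpha}V_\mu$. On $\cM_1$ we have $X_j=c_jX$, where
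$$
c_j=\la\alpha,\nabla p_j(v)\ra/\la\alpha,v\ra\in\mathcal O .
$$
In the case of $\cM^+$, Step 1 shows that $X$ has constant rank on $\cM_1$. Its cokernel is then free, and the torsion class defined by $\varphi$ vanishes.

In the case of $\cM^-$, we use that $\exp(2\pi\beta/|\beta|^2)\in K_0$ for every root $\beta$. So the weights of $V^{K_0}$ satisfy $\la\mu,\beta\ra\in|\beta|^2\Z$. Unless $\alpha$ is a long root of $C_r$, some root $\beta$ satisfies $2\la\alpha,\beta\ra=|\beta|^2$. The weights in $\R\alpha$ then lie in $2\Z\alpha$ and are trivial on $\Gamma$, so that $\cM_1=0$.

\smallskip
{\it Step 3.} There remains the case that $\varphi\in\cM^-$ and $M$ is $\Sp(r)$ or the Grassmannian of $r$-planes in $\HH^{2r}$. Then $\fp_\C$ consists of the symmetric, respectively of all, $2r\times2r$ matrices, and $\psi$ has poles only along $\det=0$. Suppose that $\psi=U/\det^k$, where $k\geq1$ and $U$ is not divisible by $\det$. Then $U$ has degree $2rk+1$.

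Since $\psi|\fa=\sum\varphi_\mu/(i\la\mu,v\ra)$ is linear, $\psi$ is locally bounded on the real space $\fp$. Hence $U$ vanishes to order at least $2k$ at the singular matrices in $\fp$. These are Zariski dense in the variety of complex matrices of corank at least two.

On the other hand, $U$ is nonzero at some matrix of corank one. After a change of bases, this matrix is $\operatorname{diag}(0,1,\dots,1)$. Then $U(\operatorname{diag}(0,t_2,\dots,t_{2r}))$ is nonzero and divisible by $(t_2\cdots t_{2r})^{2k}$. This gives $2k(2r-1)\le 2rk+1$, which is false for $r\ge2$.
\end{proof}

\section{The Second Variation}\label{sec:second}

Let $J=-\nabla_t^2-R(\cdot,\dot\gamma)\dot\gamma$ be the Jacobi operator on periodic vector fields along $\gamma\in\Xi$. We write $J^{-1}$ for its inverse on the orthogonal complement of the kernel, extended by zero. Given $h$, define a vector field $F$ along $\gamma$ by
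$$
\la F,w\ra=\tfrac12(\nabla_wh)(\dot\gamma,\dot\gamma)-(\nabla_{\dot\gamma}h)(\dot\gamma,w).
$$
With $\la\cdot,\cdot\ra_\gamma$ denoting the mean of the inner product along $\gamma$, put
$$
D(h)=\int_\Xi\la F,J^{-1}F\ra_\gamma+\frac1n\int_M\Big(\frac14(\tr h)^2-\frac12|h|^2\Big).
$$
This quadratic form is continuous on $H^1$. We will see in Section \ref{sec:main} that it is the mean second order loss of squared length relative to volume.

\begin{proposition}\label{positive}
Let $M$ be as in Theorem \ref{main} {\rm (1)}. Then $D$ is positive definite on $\cN$.
\end{proposition}

In class I we have $\cN=0$ by Theorem \ref{MT}. For the rest of this section we assume that $r\ge2$ and $\hat h=0$. By Proposition \ref{flats}, it is enough to prove the following:
\begin{equation}\label{goal}
D(h)\ge0,\ \text{and equality implies that $h$ is trivial along $\fa$.}
\end{equation}

We first reduce $D$ to the flat directions. Fix $v\in\Phi$. Let $\fg$ act on functions on $G$ by left invariant vector fields, and put $h_{yz}(x)=h(xy,xz)$ and $f=h_{vv}/2$. For an eigenvector $w\in\fp$ of $R(\cdot,v)v$ with eigenvalue $\kappa$, set $F_w=wf-vh_{vw}$ and
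$$
D(v,w)=\la F_w,(-v^2-\kappa)^{-1}F_w\ra+\tfrac12\la f,h_{ww}\ra-\tfrac12\|h_{vw}\|^2 ,
$$
with inner products in $L^2(G)$. By irreducibility, the mean of $v\otimes v$ over $O$ is $1/n$ times the identity. Hence $D(h)$ is the sum of the $D(v,w)$ over an orthonormal eigenbasis of $\fp$. Let
$$
Z=\{z\in\fp\mid z\perp v,\ [z,v]=0\}.
$$

\begin{lemma}\label{pestov}
$D(h)$ is the trace of the quadratic form $D(v,\cdot)$ on $Z$.
\end{lemma}

\begin{proof}
Since $\hat h=0$, we can write $f=vu$ with $u$ smooth. From $F_v=-vf$ we get $D(v,v)=\|f\|^2+\|f\|^2-2\|f\|^2=0$.

The directions with $\kappa>0$ are handled by a version of the Pestov identity \cite{PS}. Choose an orthonormal basis $w_1,\dots,w_d$ of their span with $w_i\in\fp_{\alpha_i}$ and $\la\alpha_i,v\ra>0$. There are $k_i\in\fk$ with
$$
[k_i,v]=w_i,\qquad [v,w_i]=\kappa_ik_i,\qquad [k_i,w_i]=-\alpha_i/\la\alpha_i,v\ra .
$$
The negative of the reflection in $v^\perp$ permutes the $\alpha_i$. Hence $\sum[k_i,w_i]=-d\,v$. We have $k_if=h_{vw_i}$, and so $F_{w_i}=w_ivu-vk_ivu=(-v^2-\kappa_i)k_iu$. Integration by parts gives
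\begin{align*}
\sum\la F_{w_i},k_iu\ra&=\sum\big(\la w_if,k_iu\ra+\la k_if,k_if-w_iu\ra\big)\\
&=\sum\big(\|k_if\|^2+\la f,[k_i,w_i]u\ra\big)=\sum\|k_if\|^2-d\|f\|^2 .
\end{align*}
Furthermore $\sum k_i^2f=\sum h_{w_iw_i}-2d\,f$, so that
$$
\sum\la f,h_{w_iw_i}\ra=2d\|f\|^2-\sum\|k_if\|^2.
$$
These two identities give $\sum D(v,w_i)=0$.
\end{proof}

For $z\in Z\cap\fa$, Parseval's identity gives $D(v,z)=\int_G\sum_\mu d_\mu(v,z)$. With the abbreviations $q=q_\mu(x)$ and $\mu_v=\la\mu,v\ra$, the summand is
$$
d_\mu(v,z)=\Big|q_{vz}-\frac{\mu_z}{2\mu_v}q_{vv}\Big|^2+\frac14\operatorname{Re}(q_{vv}\bar q_{zz})-\frac12|q_{vz}|^2 .
$$
If $\mu_v=0$, then $q_{vv}=0$ and the first term is omitted. For a root plane $\Pi$, we let $d_\mu(\Pi)$ and $D(\Pi)$ be the sums of $d_\mu(v,z)$ and $D(v,z)$ over the two or three lines $\R v$ with $v\in\Phi\cap\Pi$. Here $z\in\Pi$ is a unit vector orthogonal to $v$.

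The number $d_\mu(\Pi)$ does not change when $\mu\otimes\eta+\eta\otimes\mu$ is added to $q$. To see this, we may take $q$ and $\eta$ real. Whether or not $\mu_v$ vanishes, the polarization of $d_\mu(v,z)$ at these two forms is
$$
\tfrac12(\mu_v\eta_z-\mu_z\eta_v)q_{vz}+\tfrac14(\mu_v\eta_vq_{zz}-\mu_z\eta_zq_{vv}).
$$
As the frame $(v,z)$ rotates, this is a trigonometric polynomial with frequencies $0,2,4$. It changes sign under $(v,z)\mapsto(z,-v)$, so only the frequency $2$ occurs. Its sum over two or three equally spaced lines is therefore zero.

Let $\Pi$ be a square plane, spanned by $v,z\in\Phi$. If $\mu_v\mu_z\ne0$, we can use this freedom to achieve $q_{vv}=q_{zz}=0$. If exactly one of $\mu_v,\mu_z$ vanishes, we can achieve $q|\Pi=0$. Thus
\begin{equation}\label{square}
d_\mu(\Pi)=\begin{cases}
|a_\mu|^2,\quad a_\mu=-q(\mu_vz-\mu_zv)/(2\mu_v\mu_z),&\text{if }\mu_v\mu_z\ne0,\\
-|a_\mu|^2,\quad a_\mu=q_{vz},&\text{if }\mu_v=\mu_z=0,\\
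0&\text{otherwise.}
\end{cases}
\end{equation}
The negative terms have to be compensated by other planes or other frequencies.

\begin{lemma}\label{planes}
Let $M$ be of class {\rm III} and let $\Pi$ be a root plane. Then $D(\Pi)\ge0$, and equality implies that $h$ is trivial along $\Pi$.
\end{lemma}

\begin{proof}
Let $\Pi$ be hexagonal. If $\mu\perp\Pi$, then $q|\Pi=0$. Otherwise we may assume that $q|\Pi$ is $c$ times the metric. If some $\mu_v$ vanishes, then $c=0$. If none does, then $d_\mu(\Pi)=\frac14|c|^2\sum(1+\mu_z^2/\mu_v^2)$. This proves the claim, which is an infinitesimal form of Loewner's torus inequality.

A square plane is one of the three conjugate planes $\Pi_i=e_i^\perp$ of a subsystem of type $A_3$. So $3D(\Pi)=\sum D(\Pi_i)$. We restrict $q$ and $\mu$ to the span of this subsystem. If $\mu=0$, then $q=0$. Otherwise a negative term occurs only if $\mu$ is a multiple of some $e_i$, say of $e_1$. Then $q|\Pi_1=c(t_2^2-t_3^2)$ in the coordinates $t_i$, and \eqref{square} gives
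$$
d_\mu(\Pi_1)=-|c|^2,\qquad d_\mu(\Pi_2)=d_\mu(\Pi_3)=|c|^2 .
$$
So $\sum_id_\mu(\Pi_i)\geq0$ for all $\mu$, with equality only if $q$ vanishes on each $\Pi_i\cap\mu^\perp$.
\end{proof}

\begin{lemma}\label{spin}
The conclusion of Lemma \ref{planes} also holds in class {\rm II}.
\end{lemma}

\begin{proof}
The plane $\Pi$ is a maximal abelian subspace for a totally geodesic $\Sp(2)$, and $D(\Pi)$ is the average of the corresponding numbers for its translates. So we may assume that $M$ is the group $S=\Spin(5)$.

Put $y_1=e_1\wedge e_2$ and $y_2=e_3\wedge e_4$ in $\mathfrak{so}(5)$. Then $v,z=y_1\pm y_2$. The flats are given by $x_1\exp(t_1y_1+t_2y_2)x_2^{-1}$, and the $a_\mu$ are functions of $(x_1,x_2)\in S\times S$. Let $U\cong\mathrm U(2)$ be the centralizer of $y_1$, and let $b$ be the average of $a_0$ under right translations by $U\times U$.

Restrict $h$ to $x_1Ux_2^{-1}$ and average it over the center $\exp(\R y_1)$ of $U$. On the quotient $\SO(3)=\R P^3$ we obtain a function $\varphi$ from $h(y_1,y_1)$, and a tensor $h'$ from the directions orthogonal to $y_1$. We have $y_1\pm y\in O$ for all $U$-conjugates $y$ of $y_2$. So if $g'$ is the invariant metric of $\R P^3$ with $|y_2|=1$, the tensor $h'+\varphi g'$ integrates to zero over all closed geodesics. It is trivial by Theorem \ref{MT}. Hence the $a_{(0,k)}$, $k\in\Z$, are the Fourier coefficients of $2\varphi$ along the geodesic $\exp(ty_2)$.

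Averaging over closed geodesics multiplies the mean square of a matrix coefficient of the $(2l+1)$-dimensional representation of $\SO(3)$ by $1/(2l+1)$. This is at most $1/3$ for $l\geq1$. Therefore
$$
\sum_{k\ne0}\|a_{(0,k)}\|^2\ge2\|a_0-b\|^2 .
$$
Let $w\in S$ represent the Weyl group element exchanging $y_1$ and $y_2$, and let $\tau$ be right translation by $(w,w)$. It exchanges the frequencies $(0,k)$ and $(k,0)$, and $\tau a_0=-a_0$. By \eqref{square},
\begin{equation}\label{spinbound}
D(\Pi)\ge4\|a_0-b\|^2-\|a_0\|^2=3\|a_0\|^2-4\|b\|^2 .
\end{equation}

To estimate $b$, consider functions $\psi,\psi'$ on $S$ with the same Casimir eigenvalue $c>0$, right invariant under $U$ and $wUw^{-1}$ respectively. Write $L_{ij}=e_i\wedge e_j$. Then $c\la\psi,\psi'\ra=\sum_{i<j}\la L_{ij}\psi,L_{ij}\psi'\ra$. Each of the two functions has six nonzero derivatives $L_{ij}$, all of the same norm, and only four pairs $ij$ are common to both. Thus
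\begin{equation}\label{twothirds}
|\la\psi,\psi'\ra|\le\tfrac23\|\psi\|\,\|\psi'\| .
\end{equation}
The averages of $h$ over the left and over the right translations of $S$ have vanishing Funk transform. They are zero by Lemma \ref{noquadric}. So $b$ has mean zero in each variable, and \eqref{twothirds}, applied in both variables, gives $|\la b,\tau b\ra|\le\frac49\|b\|^2$. It follows that
$$
\|b\|^4=\tfrac14\la b-\tau b,a_0\ra^2\le\tfrac{13}{18}\|b\|^2\|a_0\|^2 .
$$
Now \eqref{spinbound} gives $D(\Pi)\ge\frac19\|a_0\|^2$. If $D(\Pi)=0$, then $a_0=0$, and all $a_\mu$ vanish by \eqref{square}.
\end{proof}

One family requires a separate argument.

\begin{lemma}\label{grass}
If $M$ is the Grassmannian of oriented $3$-planes in $\R^N$ with $N\ge7$, then $h$ is trivial along $\fa$.
\end{lemma}

\begin{proof}
The space $M$ contains the Grassmannian of oriented $2$-planes in $\R^6=\C^3$, and hence a totally geodesic $\C P^2$ whose lines are Helgason spheres. By Theorem \ref{MT}, $\rho_h$ vanishes on all translates of the Helgason planes and of the $\sigma_\Pi$. By Lemma \ref{hex}, it vanishes on all translates of the hexagonal planes. So $q_\mu$ vanishes on $\Pi\cap\mu^\perp$ for hexagonal $\Pi$; in the case $\mu\perp\Pi$ this follows from $\hat h=0$.

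A flat has the form $u_1(t_1)\wedge u_2(t_2)\wedge u_3(t_3)$, where the $u_i(t)=a_i\cos t+b_i\sin t$ are the unit circles of three orthogonal planes $P_i\subset\R^N$. By Lemma \ref{rootplanes} (3), the pull-back of $h$ is, up to a trivial tensor,
$$
\varphi_1(t_1)(dt_2^2-dt_3^2)+\varphi_2(t_2)(dt_3^2-dt_1^2)+\varphi_3(t_3)(dt_1^2-dt_2^2),
$$
where the $\varphi_i$ have mean zero. The number $2\varphi_2(0)$ is the mean of $h(\partial_3,\partial_3)-h(\partial_1,\partial_1)$ over the torus $t_2=0$. For fixed $a_2$ it is thus an antisymmetric function $\Lambda(P_3,P_1)$ of two orthogonal planes in $a_2^\perp$.

On the other hand, $\rho_h(\partial_2\wedge\partial_3)=\varphi_2''(t_2)-\varphi_3''(t_3)$. So $\varphi_2$ is determined by the torus $t_1=0$, which does not involve $b_1$. Given $y\perp a_2,P_1,P_3$, we can choose $b_2\perp y$, because $N\ge7$. Hence $\Lambda$ does not change when a vector of $P_1$ is rotated towards $y$. By antisymmetry the same holds for $P_3$. Viewed as a function on $\SO(a_2^\perp)$, it is therefore annihilated by left invariant vector fields that generate the Lie algebra. So $\Lambda$ is constant, and by antisymmetry it is zero. Thus all $\varphi_i$ vanish.
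\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
We verify \eqref{goal}. The Lie triple system $Z$ is the sum of its center and of irreducible factors, which correspond to the components of the system of roots orthogonal to $v$. The center is a line for type $A_r$, and is zero otherwise. The form $D(v,\cdot)$ is invariant under the stabilizer $K_v$. So these summands are orthogonal for it, and on each of them it is a constant $\lambda$ times the metric.

If $\Pi$ is a root plane with orthonormal basis $v,z$, its root lines are conjugate under the stabilizer of $\Pi$ in the Weyl group. So $D(v,z)$ equals $D(\Pi)/2$ or $D(\Pi)/3$. In particular, $\lambda\ge0$ on each factor that contains an element of $\Phi$.

Let $M$ be of class II. Then $Z$ is irreducible and meets $\Phi$. Hence $D(h)\ge0$, and equality implies that $h$ is trivial along all root planes. In that case $q_0=0$. Moreover, for every $x$, the quadratic form $z\mapsto\rho_h(xv\wedge xz)$ vanishes on $O\cap Z$. By Lemma \ref{noquadric} it vanishes on $Z$. Thus $q_\mu(\mu_vz-\mu_zv)=0$ for all $v\in\Phi$ and $z\in\fa$. Choosing $v$ with $\mu_v\ne0$, we see that $q_\mu$ vanishes on $\mu^\perp$.

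Let $M$ be of class III. By Lemmas \ref{planes} and \ref{rootplanes} (1), it suffices to show that $D(h)\ge0$, and that equality forces all constants $\lambda$ to vanish. For the types $B_r$ and $D_r$ with $r\geq4$, and for $E_6,E_7,E_8,F_4$, the roots orthogonal to $v$ form the systems
$$
A_1+B_{r-2},\quad A_1+D_{r-2},\quad A_5,\quad D_6,\quad E_7,\quad C_3 .
$$
Every component contains a long root, and the claim follows. For $A_2$ and $G_2$, the space $Z$ has only one summand, and $\lambda=D(\fa)/3\geq0$.

For $A_r$ with $r\ge3$ and for $B_3$, there are two summands $Z'$ and $Z''$, with constants $\lambda'$ and $\lambda''$, and $Z'$ meets $\Phi$. Let $z$ be a unit vector orthogonal to $v$ in a hexagonal plane through $v$. The squared length $c$ of its component in $Z''$ is $(r+1)/(3r-3)$ for $A_r$, and $2/3$ for $B_3$. We have $D(v,z)=(1-c)\lambda'+c\lambda''\geq0$, and so
$$
D(h)=\frac{\dim Z''}{c}\,D(v,z)+\Big(\dim Z'-\frac{1-c}c\dim Z''\Big)\lambda' .
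$$
The last coefficient is positive for $A_r$, where $\dim Z''=1$, $\dim Z'\ge2$ and $c>1/3$. It is also positive for $\Spin(7)$, where $\dim Z'=\dim Z''=3$. The other spaces of type $B_3$ are those of Lemma \ref{grass}. For them $h$ is trivial along $\fa$, so all $D(\Pi)$ vanish and $D(h)=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We use the finite dimensional reduction of the energy near a nondegenerate critical manifold; compare \cite{We}. For $g=g_0+h$, let $\mathcal E_g(c)=\frac1{2\pi}\int_0^{2\pi}g(\dot c,\dot c)\,dt$ on the space of $H^1$-loops. A periodic Jacobi field along $\gamma\in\Xi$ has no linearly growing component, so it is the restriction of a Killing field. Thus $\ker J=T_\gamma\Xi$, and $\Xi$ is a nondegenerate critical manifold of $\mathcal E_{g_0}$.

The loops $\exp_\gamma\zeta$ with $\zeta$ small and $L^2$-orthogonal to $\ker J$ form a tubular neighborhood of $\Xi$. There we have
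$$
\mathcal E_g(\exp_\gamma\zeta)=1+\hat h(\gamma)+2\la F,\zeta\ra_\gamma+\la J\zeta,\zeta\ra_\gamma+\cdots,
$$
where the dots stand for terms of order at least three in $(h,\zeta)$. Let $h$ be small in $C^6$. By the implicit function theorem, $\mathcal E_g$ has a unique small critical point on the fiber over each $\gamma$. Its critical value is
\begin{equation}\label{reduced}
e_g(\gamma)=1+\hat h(\gamma)-\la F,J^{-1}F\ra_\gamma+O(\|h\|_{C^6}^3).
\end{equation}
The critical points of $e_g$ on $\Xi$ correspond to the closed geodesics of $g$ near $\Xi$, and these have length $2\pi\sqrt{e_g}$. In particular $(\ell(g)/2\pi)^2\le\min e_g$. As in \cite{APB}, we compare the minimum with the mean.

\begin{proof}[Proof of Theorem \ref{main} {\rm (1)}]
Fix an integer $s>6+n/2$. Let $g$ be close to $g_0$ in $C^k$ with $k$ large, and assume that $\SR(g)\ge\SR(g_0)$. By Ebin's slice theorem \cite{Eb}, we can apply a diffeomorphism and a rescaling so that $h=g-g_0$ is divergence free, is small in $H^{5s}$, and satisfies $\int_M\tr h=0$. We will show that $h=0$.

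The function $\hat h$ has mean zero, and
$$
\Big(\frac{\Vol(M,g)}{\Vol(M,g_0)}\Big)^{2/n}=1+\frac1n\int_M\Big(\frac14(\tr h)^2-\frac12|h|^2\Big)+O(\|h\|_{C^0}^3).
$$
By assumption, the left-hand side is at most $\min e_g$. If $\bar e$ is the mean of $e_g$, then \eqref{reduced} gives
$$
\tfrac12\|e_g-\bar e\|_{L^1}\le\bar e-\min e_g\le-D(h)+C\|h\|_{C^6}^3 .
$$
Using \eqref{reduced} once more, we obtain
$$
D(h)\le C\|h\|_{C^6}^3,\qquad\|\hat h\|_{L^1}\le C\|h\|_{C^6}^2 .
$$
Hence $\|\hat h\|_{H^3}^2\le C\|\hat h\|_{L^1}\|\hat h\|_{C^6}\le C\|h\|^3_{C^6}$.

Write $h=h_0+h_1$ with $h_0\in\cN$ and $h_1\perp\cN$. The estimate of Theorem \ref{stability} extends to $H^{5s}$ by continuity, and gives $\|h_1\|_{H^2}\le C\|h\|_{C^6}^{3/2}$. Since $\cN$ is finite dimensional, Proposition \ref{positive} gives
$$
c\|h_0\|^2_{L^2}\le D(h_0)\le D(h)+C\|h_1\|_{H^1}\|h\|_{H^1}
$$
with $c>0$. Altogether $\|h\|_{L^2}^2\le C\|h\|_{C^6}^{5/2}$.

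The loss of derivatives is removed by interpolation, as in \cite{CDS}. We have $\|h\|_{C^6}\le C\|h\|_{H^s}\le C\|h\|_{L^2}^{4/5}\|h\|_{H^{5s}}^{1/5}$, and therefore
$$
\|h\|_{L^2}^2\le C\,\|h\|_{L^2}^2\,\|h\|_{H^{5s}}^{1/2}.
$$
If $\varepsilon$ is small, this forces $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (2)}]
On a sphere, we take non-round Zoll metrics of revolution close to $g_0$. Their geodesics have length $2\pi$, and their volume is that of $g_0$; see \cite{Bs}, Chapters 2 and 4.

Let $M$ be Hermitian with $r\ge2$, and let $M\subset P(W)$ be its minimal equivariant projective embedding. Then $g_0$ is induced by the Fubini--Study metric of a Hermitian inner product $Q_0$ on $W$, and the Helgason spheres are the projective lines contained in $M$; see \cite{Mo}. Any other inner product $Q$ induces a K\"ahler metric $g_Q$ in the same K\"ahler class, and thus of the same volume.

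For $g_Q$ the lines are still totally geodesic spheres of curvature one. If $Q$ is close to $Q_0$, their great circles form a section of the tubular neighborhood of $\Xi$, so $e_{g_Q}\equiv1$. By compactness, every closed geodesic of $g_Q$ of length at most $2\pi$ is close to $\Xi$. Hence $\ell(g_Q)=2\pi$ and $\SR(g_Q)=\SR(g_0)$.

If $g_Q=g_{Q'}$, then $\log(Q/Q')$ is pluriharmonic on $M$, hence constant. Since $M$ spans $P(W)$, the forms $Q$ and $Q'$ are then proportional. So the metrics $g_Q$ depend on $(\dim W)^2-1$ parameters. This number exceeds $\dim G$, because $M\ne P(W)$.

On the other hand, a homothety from $g_Q$ to $g_0$ is an isometry. It is holomorphic or antiholomorphic, because $g_0$ has only one parallel complex structure up to sign. The pull-backs of $g_0$ under such maps form finitely many orbits $G_\C/G$, each of dimension $\dim G$. So almost no $g_Q$ is homothetic to $g_0$.
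\end{proof}

\section{Conjecture}\label{sec:conj}

We expect the metrics $g_Q$ to play the same role on Hermitian spaces as the Zoll metrics do on spheres.

\begin{conjecture}
Let $M$ be Hermitian of rank at least two. Then $\SR(g)\le\SR(g_0)$ for all $g$ close to $g_0$, and equality holds only if $g$ is homothetic to one of the metrics $g_Q$.
\end{conjecture}

\begin{remark}
The second variation has the sign predicted by the conjecture: if $\hat h=0$, then $D(h)\ge0$. Indeed, $D(h)$ is a positive multiple of $D(\Pi)$ for a square plane $\Pi$, which lies in a totally geodesic quadric $\SO(5)/(\SO(2)\times\SO(3))$. There the proof of Lemma \ref{spin} applies with one variable instead of two, and with $\R P^2$ in place of $\R P^3$. The factor $1/3$ becomes $P_2(0)^2=1/4$, so \eqref{spinbound} becomes $D(\Pi)\ge5\|a_0\|^2-6\|b\|^2$. From \eqref{twothirds} we get $\la b,\tau b\ra\ge-\frac23\|b\|^2$, and thus $\|b\|^2\le\frac56\|a_0\|^2$. This does not prove the conjecture, since the metrics $g_Q$ show that $D$ is degenerate.
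\end{remark}

\begin{thebibliography}{ABHS}

\bibitem[AB]{AB} A.~Abbondandolo, G.~Benedetti, {\it On the local systolic optimality of Zoll contact forms}, Geom. Funct. Anal. {\bf 33} (2023), 299--363.

\bibitem[ABHS]{ABHS} A.~Abbondandolo, B.~Bramham, U.~Hryniewicz, P.~Salom\~ao, {\it A systolic inequality for geodesic flows on the two-sphere}, Math. Ann. {\bf 367} (2017), 701--753.

\bibitem[APB]{APB} J.~C.~\'Alvarez Paiva, F.~Balacheff, {\it Contact geometry and isosystolic inequalities}, Geom. Funct. Anal. {\bf 24} (2014), 648--669.

\bibitem[Be]{Be} M.~Berger, {\it Du c\^ot\'e de chez Pu}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 5} (1972), 1--44.

\bibitem[Bs]{Bs} A.~L.~Besse, {\it Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[CDS]{CDS} C.~Croke, N.~Dairbekov, V.~Sharafutdinov, {\it Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. {\bf 352} (2000), 3937--3956.

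\bibitem[EG]{EG} M.~Eastwood, H.~Goldschmidt, {\it Zero-energy fields on complex projective space}, J. Differential Geom. {\bf 94} (2013), 129--157.

\bibitem[Eb]{Eb} D.~Ebin, {\it The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. {\bf 15} (1970), 11--40.

\bibitem[Fu]{Fu} P.~Funk, {\it \"Uber Fl\"achen mit lauter geschlossenen geod\"atischen Linien}, Math. Ann. {\bf 74} (1913), 278--300.

\bibitem[GG]{GG} J.~Gasqui, H.~Goldschmidt, {\it Radon transforms and the rigidity of the Grassmannians}, Ann. of Math. Studies {\bf 156}, Princeton University Press, 2004.

\bibitem[Gu]{Gu} V.~Guillemin, {\it The Radon transform on Zoll surfaces}, Adv. Math. {\bf 22} (1976), 85--119.

\bibitem[He1]{He1} S.~Helgason, {\it Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[He2]{He2} S.~Helgason, {\it The inversion of the X-ray transform on a compact symmetric space}, J. Lie Theory {\bf 17} (2007), 307--315.

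\bibitem[Ki]{Ki} K.~Kiyohara, {\it Riemannian metrics with periodic geodesic flows on projective spaces}, Japan. J. Math. {\bf 13} (1987), 209--234.

\bibitem[KTV]{KTV} S.~Klein, G.~Thorbergsson, L.~Verh\'oczki, {\it On the Funk transform on compact symmetric spaces}, arXiv:0903.4754.

\bibitem[KR]{KR} B.~Kostant, S.~Rallis, {\it Orbits and representations associated with symmetric spaces}, Amer. J. Math. {\bf 93} (1971), 753--809.

\bibitem[Mc]{Mc} W.~M.~McGovern, {\it Rings of regular functions on nilpotent orbits and their covers}, Invent. Math. {\bf 97} (1989), 209--217.

\bibitem[Mi]{Mi} R.~Michel, {\it Probl\`emes d'analyse g\'eom\'etrique li\'es \`a la conjecture de Blaschke}, Bull. Soc. Math. France {\bf 101} (1973), 17--69.

\bibitem[Mo]{Mo} N.~Mok, {\it Metric rigidity theorems on Hermitian locally symmetric manifolds}, World Scientific, 1989.

\bibitem[PS]{PS} L.~Pestov, V.~Sharafutdinov, {\it Integral geometry of tensor fields on a manifold of negative curvature}, Siberian Math. J. {\bf 29} (1988), 427--441.

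\bibitem[Ra]{Ra} D.~Ragozin, {\it Zonal measure algebras on isotropy irreducible homogeneous spaces}, J. Funct. Anal. {\bf 17} (1974), 355--376.

\bibitem[Ts]{Ts} C.~Tsukamoto, {\it Infinitesimal Blaschke conjectures on projective spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 14} (1981), 339--356.

\bibitem[We]{We} A.~Weinstein, {\it Bifurcations and Hamilton's principle}, Math. Z. {\bf 159} (1978), 235--248.

\end{thebibliography}

\end{document}
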